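# The global Gross–Prasad conjecture for special orthogonal groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the global Gross–Prasad conjecture for tempered cuspidal representations of special orthogonal groups, in all ranks and codimensions and over every number field. The new direction is that a nonzero central L-value, together with the necessary local conditions, forces a nonzero period.

## 1. Introduction

Let $F$ be a number field and $\psi$ a nontrivial character of $F\backslash\mathbb A$. Write $[G]=G(F)\backslash G(\mathbb A)$. Suppose a nondegenerate quadratic space decomposes as
$$U=\langle z_1,\dots,z_\ell\rangle\oplus(Fe\perp U')\oplus\langle z_1^*,\dots,z_\ell^*\rangle,\tag{1}$$
where the pairs $z_i,z_i^*$ span mutually orthogonal hyperbolic planes with complement $Fe\perp U'$. Put $z_{\ell+1}=e$. Let $N_\ell$ be the unipotent radical of the stabilizer of the flag defined by $z_1,\dots,z_\ell$, and put $\psi_\ell(u)=\psi(\sum_i(uz_{i+1},z_i^*))$. The *Bessel coefficient* and *Bessel period* are
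$$\mathcal F_{\ell,e}\varphi(h)=\int_{[N_\ell]}\varphi(uh)\psi_\ell(u)^{-1}du,\qquad \mathcal P(\varphi,\varphi')=\int_{[\mathrm{SO}(U')]}\mathcal F_{\ell,e}\varphi(h)\,\varphi'(h)\,dh.$$
For $\ell=0$ this is the diagonal period on $\mathrm{SO}_{n+1}\times\mathrm{SO}_n$. Over a local field, $\mathcal B(X,Y)=\mathcal B(Y,X)$ denotes the space of continuous bilinear forms with the same equivariance.

Fix spaces $V,W$, related as in (1) in either order, with $\dim V=a+1$ and $\dim W=b$, where $a,b\ge2$ are even. As usual, $W$ is not a hyperbolic plane. Let $\pi,\sigma$ be irreducible cuspidal representations of $\mathrm{SO}(V)$ and $\mathrm{SO}(W)$, tempered at every place. Their transfers to $\mathrm{GL}_a$ and $\mathrm{GL}_b$ are
$$\Pi=\boxplus_{i\in I_0}\Pi_i,\qquad\Sigma=\boxplus_{j\in J_0}\Sigma_j.$$
The $\Pi_i$ are distinct cuspidal representations of symplectic type, and the $\Sigma_j$ are distinct cuspidal representations of orthogonal type.

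**Theorem 1.** *The following are equivalent.*

*(a) The Bessel period is nonzero on $\pi\otimes\sigma$, for some realization of $\sigma$ in the space of cusp forms.*

*(b) $\mathcal B(\pi_v,\sigma_v)\neq0$ for every $v$, and $L(\frac12,\Pi\times\Sigma)\ne0$.*

The realization matters only when $\sigma$ has multiplicity two. Theorem 1 is the conjecture of Gross and Prasad [GP], and the orthogonal case of [GGP, Conjecture 24.1]. Its case $\ell=0$ is Conjecture 1.1 in Emory's paper [E]. In the notation of [E] we obtain the following, for all $n\geq2$.

**Corollary 2.** *Let $\pi_{n+1},\pi_n$ be tempered cuspidal representations of $\mathrm{GSpin}_{n+1}$ and $\mathrm{GSpin}_n$ of multiplicity one, with $V_n$ not a hyperbolic plane and $\omega_{\pi_{n+1}}\omega_{\pi_n}=\omega^2$. Suppose $\omega_{\pi_n}=\chi^2$ for a Hecke character $\chi$. Then $\mathcal P_\omega\neq0$ if and only if nonzero local invariant forms exist at every place and $L(\frac12,\pi_{n+1}\times\pi_n\otimes\omega^{-1})\ne0$.*

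Indeed, twisting by $\chi^{-1}\circ N$ and $(\chi\omega^{-1})\circ N$, with $N$ the spinor norm, reduces this to Theorem 1.

**Previous results.** The conjecture was known for $\mathrm{SO}_3\times\mathrm{SO}_2$ (Waldspurger), for $\mathrm{SO}_4\times\mathrm{SO}_3$ (Harris–Kudla, Ichino), and in endoscopic cases of $\mathrm{SO}_5\times\mathrm{SO}_4$ (Gan–Ichino). These are the cases treated in [E]. Furusawa and Morimoto [FM] treated $\mathrm{SO}_5\times\mathrm{SO}_2$, and special Bessel periods on $\mathrm{SO}_{2n+1}\times\mathrm{SO}_2$.

In general rank, (a)⇒(b) is due to Ginzburg–Jiang–Rallis [GJR] for generic representations, and to Jiang–Zhang [JZ, Theorem 5.7] in general. Both works obtain the converse under unproved hypotheses on Fourier coefficients of residual representations. Yan [Y] has analogues for generic representations of GSpin groups and for $\mathrm{GSpin}_{2n+1}\times\mathrm{GSpin}_2$.

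The unitary conjecture was proved using relative trace formulas; see [BCZ]. For orthogonal groups, Mao and Wan [MaW] recently set up such a comparison and proved its fundamental lemma for the unit element, leaving transfer and the spectral comparison open. I was unable to consult the recent preprint arXiv:2612.11392, on Bessel periods and theta correspondence.

**What is new** is (b)⇒(a), with no restriction on rank, inner form, ramification or archimedean type. The proof uses the endoscopic classification and the local Gross–Prasad theorem. We do not prove the Ichino–Ikeda formula, or the GSpin statement when $\omega_{\pi_n}$ is not a square.

**Method.** The twisted descent of [JZ], which builds on [GRS], needs a Bessel coefficient of the residual representation with parameter $\Pi\boxplus\Sigma[2]$ to be nonzero. Here $[d]$ is the $d$-dimensional representation of Arthur's $\mathrm{SL}_2$. We start instead from $\Pi[3]\boxplus\Sigma[2]$, where the corresponding coefficient is nonzero because a certain nilpotent orbit is not special.

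Passing to constant terms, we obtain either the desired period or a cuspidal representation $\rho$ with parameter $\Pi_I[2]\boxplus\Sigma$ for some $I\neq\emptyset$. A local theorem shows that $\rho$ is then as non-tempered at every place as its parameter allows. This gives a cuspidal Eisenstein series on a maximal parabolic a double pole, which is impossible.

## 2. Notation and results used

Local representations are smooth and of finite length, and are Casselman–Wallach representations at archimedean places. We write $\times,\rtimes$ for normalized induction and $\nu=|\det|$. Irreducible representations of general linear groups are identified with their parameters.

The letter $\delta$ always denotes a unitary discrete series representation of a general linear group. For tempered $A$, we write $[A:\delta]$ for the multiplicity of $\delta$ in its parameter. For irreducible tempered $A,B$ and $-1<t<1$, the representation $A\nu^t\times B$ is irreducible.

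Conjugation by a reflection of $U'$ preserves the Bessel data and is inner on the odd orthogonal group. So nonvanishing of $\mathcal B$ or $\mathcal P$ is unaffected by outer conjugation on the even group. Up to this conjugation, every irreducible local representation is a Langlands quotient
$$Y=J(\delta_1\nu^{t_1},\dots,\delta_r\nu^{t_r};Y_0),\qquad t_1\ge\dots\ge t_r>0,\quad Y_0\text{ tempered}.$$
We call the $t_i$ its *exponents* and $Y_0$ its *tempered part*, and put
$$n_\delta(Y)=\#\{i:\delta_i\nu^{t_i}\cong\delta\nu^{1/2}\}.$$
The *infinitesimal parameter* is the infinitesimal character in the archimedean case. Otherwise it is $w\mapsto\phi_Y(w,\mathrm{diag}(|w|^{1/2},|w|^{-1/2}))$. Both are viewed in the standard representation of the dual group.

We use three general inputs. Others are stated where needed.

**(A) Classification** ([A1], completed by [AGIKMS, HD]; for inner forms [CZ, I, MR, P]). The local Langlands correspondence holds for special orthogonal groups, up to outer conjugation. This includes the tempered endoscopic character identities and the description of tempered induced representations by component groups. All constituents of a standard module have the same infinitesimal parameter.

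Every discrete automorphic representation has an Arthur parameter. For generic parameters, the local components lie in the corresponding L-packets, and multiplicity one holds for odd special orthogonal groups and for full even orthogonal groups.

**(B) The local Gross–Prasad theorem** ([W, L, CL, C]). A pair of tempered L-packets contains at most one pair $(X,Y)$ with $\mathcal B(X,Y)\ne0$, up to outer conjugation. If $X$ lives on the odd group, its component-group character satisfies
$$\chi_X(\delta)=\varepsilon(\tfrac12,\delta\otimes\phi_Y)\,(\det\phi_Y)(-1)^{\dim\delta/2}\tag{2}$$
for every symplectic $\delta\subset\phi_X$.

**(C) Reduction to codimension one** ([GGP, Theorem 15.1], [C]). Let $X,Y$ be irreducible representations of $\mathrm{SO}(U),\mathrm{SO}(U')$ as in (1), with $\mathcal B(X,Y)\ne0$. Then $\mathcal B(X,\eta\rtimes Y)\ne0$ for $\eta$ on $\mathrm{GL}_{\ell+1}$ in general position. Here $\eta$ is a unitary supercuspidal representation in the nonarchimedean case, and a unitary principal series in the archimedean case. We call this *padding* $Y$.

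## 3. The local theorem

In this section $F$ is any local field of characteristic zero.

**Theorem 3.** *Let $\pi,\sigma$ be irreducible tempered representations of an odd and an even special orthogonal group, with $\mathcal B(\pi,\sigma)\neq0$. Let $A\subset\phi_\pi$ be self-dual, let $B=\phi_\sigma$, and put*
$$E=J(A\nu,B\nu^{1/2};\pi).$$
*Let $W'$ be an even-dimensional space, smaller than the space of $E$, with the same discriminant as the space of $\sigma$. Suppose that an irreducible representation $\rho$ of $\mathrm{SO}(W')$ satisfies:*

1. *$\mathcal B(E,\rho)\ne0$;*
2. *its exponents are at most $\frac12$;*
3. *its infinitesimal parameter is that of $A\nu^{1/2}\oplus A\nu^{-1/2}\oplus B$.*

*Then $n_\delta(\rho)\ge[A:\delta]$ for every $\delta$.*

### 3.1. Slopes

Let $r_j(X)$ be the normalized Jacquet module for the stabilizer of a $j$-dimensional subspace, isotropic in the orthogonal case. At archimedean places we take Hausdorff coinvariants.

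Fix $\lambda\in F^\times$ with $|\lambda|\ne1$, positive if $F$ is archimedean, and put $\zeta=\lambda 1_j\in\mathrm{GL}_j$. A real number $\alpha$ is a *slope* of $r_j(X)$, or of $X$, if $\zeta$ has an eigenvalue of absolute value $|\lambda|^{j\alpha}$ on $r_j(X)$.

We also induce over finite-dimensional local $\mathbb C$-algebras $R$. For nilpotent $x\in R$, put $\nu^x=\exp(x\log\nu)$. Fix $\delta$ on $\mathrm{GL}_d$.

**Lemma 4.** *(i) Let $Y=\delta_1\nu^{t_1}\times\dots\times\delta_r\nu^{t_r}\rtimes Y_0$, with $Y_0$ tempered, $0\le t_i\le t$ and $t>0$. Its slopes are at least $-t$. Suppose $\delta\nu^t$ occurs $n$ times among the factors, and let $\omega$ be the scalar by which $\zeta$ acts on $\delta^\vee\nu^{-t}$. Then every $\mathrm{GL}_d$-invariant pairing of $r_d(Y)$ with a module finitely filtered by multiples of $\delta\nu^t$ vanishes on $(\zeta-\omega)^nr_d(Y)$.*

*(ii) The slopes of $\delta\nu^t$ are at least $t$. If all $t_i>0$, the slopes of*
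$$\delta_1\nu^{t_1+x_1}\times\dots\times\delta_r\nu^{t_r+x_r}\times\delta\nu^x$$
*are at least $0$. Slope $0$ occurs only in $r_d$, and $\mathrm{GL}_d$ acts on that part through $\delta\nu^x$.*

*Proof.* Use the Bruhat filtration. On a graded piece, the $\mathrm{GL}_j$-factor is induced from initial parts of Jacquet modules of the inducing factors. In the orthogonal case, duals of final parts of the general linear factors also occur.

By Casselman's criterion, an initial part of a tempered representation has nonnegative central exponent. A proper nonempty initial part of a discrete series has strictly positive central exponent, as does the dual of a proper nonempty final part. This gives the bounds.

At archimedean places, continuous functionals have finite transversal order along each orbit. Transversal jets of order $k$ twist a piece by the $k$-th symmetric power of the conormal space. That space lies in the Lie algebra of the unipotent radical, so $k>0$ strictly increases the slope.

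In (i), slope $-t$ therefore arises only from products of entire factors $\delta_i^\vee\nu^{-t}$, with no transversal derivative. Such a product is irreducible, and pairs with $\delta\nu^t$ only if it is a single factor with $\delta_i\cong\delta$. There are $n$ such pieces, and $\zeta$ acts on each by $\omega$. In (ii), slope $0$ arises only from the single piece given by the entire last factor. ∎

### 3.2. A mirabolic argument

The next lemma adapts Bernstein's argument for general linear groups. Let $U^+=U\perp Fe$. Let $P\subset\mathrm{SO}(U)$ stabilize an isotropic space $Z=\langle z_1,\dots,z_D\rangle$, with Levi subgroup $\mathrm{GL}_D\times\mathrm{SO}(U_0)$. Let $\Lambda$ be a representation of this Levi subgroup and $Y$ a representation of $\mathrm{SO}(U^+)$. Jacquet modules of $\Lambda$ refer to the $\mathrm{GL}_D$-factor.

**Lemma 5.** *To each $\beta\in\mathcal B(\mathrm{Ind}_P\Lambda,Y)$ one can attach forms $\beta_D,\dots,\beta_0$ on $Y\times\Lambda$, linearly and functorially in $\Lambda$, such that:*

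1. *$\beta_D=0$ only if $\beta=0$, and $\beta_j=0$ implies $\beta_{j-1}=0$.*
2. *$\beta_0$ is a Whittaker functional for $\mathrm{GL}_D$ acting on $\Lambda$, and a Bessel form for $(\mathrm{SO}(U^+),\mathrm{SO}(U_0))$.*
3. *Suppose $\beta_j\ne0$ and $\beta_{j-1}=0$. Then some slope of $r_j(Y)$ and some slope of $r_j(\Lambda)$ have sum at most $-\frac12$. If no such sum is less than $-\frac12$, then $\beta_j$ factors through a $\mathrm{GL}_j$-invariant pairing of $r_j(Y)$ with $r_j(\Lambda)\nu^{1/2}$.*

*Proof.* Put $u=\dim U$. Let $N\subset N^+$ be the unipotent radicals of the stabilizers of $Z$ in $\mathrm{SO}(U)$ and $\mathrm{SO}(U^+)$. Frobenius reciprocity identifies $\beta$ with a form $\beta_D$ that is $N$-invariant in $Y$, diagonally $\mathrm{SO}(U_0)$-invariant, and diagonally $\mathrm{GL}_D$-equivariant with character $\nu^{(u-D-1)/2}$.

The group $\mathrm{GL}_D\ltimes N^+/N$ is the mirabolic subgroup of $\mathrm{GL}_{D+1}$. Let $C_i\cong F^{i-1}$ be its $i$-th upper unipotent column. We construct $\beta_j$ so that, in addition to its $N$- and $\mathrm{SO}(U_0)$-invariance, it is:

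- equivariant in $Y$ under $C_{j+2}\cdots C_{D+1}$, for the standard generic character;
- diagonally invariant under $C_{j+1}\cdots C_D$;
- diagonally $\mathrm{GL}_j$-equivariant with character $\nu^{(u+D-1)/2-j}$.

Given $\beta_j$, take the Fourier transform of $c\mapsto\beta_j(cy,\xi)$ on $C_{j+1}$. It is a $\mathrm{GL}_j$-equivariant distribution with values in bilinear forms. The nontrivial characters of $C_{j+1}$ form one orbit. By Frobenius descent, the restriction of the distribution to this orbit is determined by its value at the standard character. Define $\beta_{j-1}$ to be that value. The Jacobian of the action on $C_{j+1}$ contributes one factor $\nu$, so $\beta_{j-1}$ has the required properties. This proves 1 and 2.

If $\beta_{j-1}=0$, the distribution is supported at $0$. Then $\beta_j(cy,\xi)$ is constant in $c$ if $F$ is nonarchimedean. If $F$ is archimedean, it is a polynomial in $c$ whose degree is uniformly bounded, by moderate growth. Let $k$ be the maximal degree.

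The part of degree $k$ is invariant under $C_{j+1}$ acting on $y$. By the listed equivariances it factors through $r_j(Y)\times r_j(\Lambda)$. The normalizing characters of these Jacquet modules restrict to $\nu^{(u-j)/2}$ and $\nu^{(D-j)/2}$ on $\mathrm{GL}_j$. Applying $\zeta$ shows that two slopes have sum $-\frac12$ if $k=0$, and sum $-\frac12-k/(j[F:\mathbb R])$ if $k>0$. This proves 3. ∎

The following reduction is in the spirit of Mœglin–Waldspurger [MW2].

**Lemma 6.** *If $X,Y$ are irreducible, $X$ lives on the odd group, and $\mathcal B(X,Y)\ne0$, then (2) holds for their tempered parts.*

*Proof.* Choose every padding $\eta$ so that it induces irreducibly with the Langlands factors and their duals. Then $\eta\rtimes J(\dots;Y_0)$ is the sum of the $J(\dots;Y_1)$ with $Y_1\subset\eta\rtimes Y_0$. Indeed, it is both a quotient of the sum of those standard modules and a submodule of the sum of the opposite ones.

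Replacing a tempered part by such a summand changes neither side of (2), since $\varepsilon(\frac12,\delta\otimes(\eta\oplus\eta^\vee))=1$ for symplectic $\delta$.

Let $t>0$ be the largest exponent of the two representations. Suppose it belongs to $X$; the other case is identical. After padding once or twice, $X$ lives on the smaller group of a pair of codimension one. Write $X$ as a quotient of $\delta'\nu^t\rtimes X_1$, where $X_1$ is obtained by deleting that Langlands factor.

By Lemma 4, all sums of slopes in Lemma 5 are nonnegative. Hence $\beta_0\ne0$, and $\mathcal B(X_1,Y)\neq0$. After finitely many steps both representations are tempered, and (B) applies. ∎

### 3.3. Trivial deformations

**Lemma 7.** *(i) For $p\ge1$ there are $R_1$ and nilpotent $x_i\in R_1$, with $x_1^{p-1}\ne0$, such that*
$$\delta\nu^{x_p}\times\dots\times\delta\nu^{x_1}\cong\delta^{\times p}\otimes R_1.$$

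*(ii) Let $m=[\phi_\pi:\delta]$. Put $k=m-1$ if $\delta$ is symplectic and $k=m$ otherwise, and assume $k\ge1$. Then $\pi$ is a summand of $\delta^{\times q}\rtimes\pi_0$ for some $q\geq1$ and some tempered $\pi_0$. Moreover, there are $R_2$ and nilpotent $y_i\in R_2$, with $y_1^{k-1}\ne0$, such that*
$$\delta\nu^{y_1}\times\dots\times\delta\nu^{y_q}\rtimes\pi_0\cong(\delta^{\times q}\rtimes\pi_0)\otimes R_2.$$

*Proof.* For (ii), choose $q$ and a Weyl group $\Gamma$ as follows. Let $R_2$ be the coinvariant algebra of $\Gamma$ acting on $\mathbb C[y_1,\dots,y_q]$.

| $\delta$ | $q$ | $\Gamma$ | nonzero in $R_2$ |
|---|---|---|---|
| not self-dual | $m$ | $S_q$ | $y_1^{q-1}$ |
| orthogonal | $m/2$ | $W(B_q)$ | $y_1^{2q-1}$ |
| symplectic, $m$ odd | $(m-1)/2$ | $W(B_q)$ | $y_1^{2q-1}$ |
| symplectic, $m$ even | $m/2$ | $W(D_q)$ | $y_1^{2q-2}$ |

In each row the last entry is $y_1^{k-1}$. The existence of $\pi_0$ follows from (A).

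Let $\mathcal I(y)$ be the induced family. The normalized intertwining operators $T_w(y):\mathcal I(y)\to \mathcal I(wy)$, for $w\in\Gamma$, are holomorphic and invertible near $0$. They satisfy the cocycle relation up to constants [A2, Theorem 2.1].

Each $T_w(0)$ is scalar. For transpositions this holds because $\delta^{\times q}$ is irreducible. It follows for $W(D_q)$, which is generated by $W(B_q)$-conjugates of transpositions. In the two middle rows, $\mathcal I(0)$ is irreducible by (A).

Rescale so that $T_w(0)=1$. The cocycle relation then holds exactly, so $\Gamma$ acts semilinearly on the family $\mathcal I_{R_2}$, commuting with the orthogonal group. On the associated graded module $\mathcal I(0)\otimes R_2$ it acts only through $R_2$. Since $R_2^\Gamma=\mathbb C$, the invariants map isomorphically onto $\mathcal I(0)$. Extending this splitting $R_2$-linearly proves (ii).

The same argument with $\Gamma=S_p$ proves (i). ∎

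### 3.4. Proof of Theorem 3

Fix $\delta$ on $\mathrm{GL}_d$ with $p=[A:\delta]\ge1$. Put $n=n_\delta(\rho)$, and define $k$ as in Lemma 7.

**Step 1: $n\ge\min(p,k)$.** We may assume $k\geq 1$. Put
$$R=(R_1\otimes R_2)/(x_1-y_1),$$
and let $x$ be the common image of $x_1$ and $y_1$. Decomposing $R_1$ and $R_2$ into cyclic $\mathbb C[x]$-modules shows that $x^{\min(p,k)-1}\ne0$ in $R$.

Write $A=A_1\times\delta^{\times p}$. The factors $A\nu$ and $B\nu^{1/2}$ commute, so Lemma 7 gives an $R$-linear surjection
$$B\nu^{1/2}\times A_1\nu\times\delta\nu^{1+x_p}\times\dots\times\big(\delta\nu^{1+x}\times\delta\nu^{x}\big)\times\delta\nu^{y_2}\times\dots\times\delta\nu^{y_q}\rtimes\pi_0\ \twoheadrightarrow\ E\otimes R.\tag{3}$$
There is an exact sequence
$$0\to\mu\nu^{1/2}\to\delta\nu\times\delta\to S\to0,$$
with $\mu$ irreducible and tempered, and $S$ a twist of a Speh representation, which is not generic [Z, T].

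The map (3) kills the submodule obtained by replacing the bracket by $\mu\nu^{1/2+x}$. Indeed, that submodule is filtered by copies of
$$(A_1\times\delta^{\times(p-1)})\nu\times(B\times\mu)\nu^{1/2}\rtimes(\delta^{\times(q-1)}\rtimes\pi_0).$$
This is a sum of standard modules, none of which has Langlands quotient $E$.

So we may replace the bracket by $S\nu^x$. Group all factors up to and including $S\nu^x$ into one general linear group. We obtain an $R$-linear surjection $\mathrm{Ind}_P\Lambda\to E\otimes R$, where $\Lambda$ has no Whittaker functional on its general linear factor.

Pad $\rho$, and let $Y$ be induced from $\eta$ and the standard module of $\rho$. Then $\mathcal B(E,Y)\ne0$. Hence $\mathcal B(\mathrm{Ind}_P\Lambda,Y)$ contains the faithful $R$-module $\mathrm{Hom}_{\mathbb C}(R,\mathbb C)$. It therefore suffices to prove that $x^n$ kills $\mathcal B(\mathrm{Ind}_P\Lambda,Y)$.

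Take $\beta$ in this space. Nongenericity gives $\beta_0=0$. By Lemma 4, the slopes of $Y$ are at least $-\frac12$, and those of $\Lambda$ are at least $0$, with equality only for $j=d$. By Lemma 5, the map $\beta\mapsto\beta_d$ is injective, and $\beta_d$ pairs $r_d(Y)$ invariantly with a module on which $\mathrm{GL}_d$ acts through $\delta\nu^{1/2+x}$. Lemma 4(i) gives
$$0=\beta_d\big((\zeta-\omega)^ny,\xi\big)=\omega^n\beta_d\big(y,(|\lambda|^{-dx}-1)^n\xi\big).$$
Since $|\lambda|^{-dx}-1$ is $x$ times a unit, $\beta_d\circ x^n=0$. Hence $\beta\circ x^n=0$, which proves Step 1.

We have $p\le[\phi_\pi:\delta]$. So Step 1 gives $n\ge p$ if $\delta$ is not symplectic, and $n\ge p-1$ if it is.

**Step 2: if $\delta$ is symplectic, then $n\equiv p\pmod 2$.** First, $\gamma(s,\delta\otimes\phi,\psi)$ depends only on the infinitesimal parameter of $\phi$. For nonarchimedean $F$ this is the usual multiplicativity. For $F=\mathbb C$ there is no symplectic $\delta$. For $F=\mathbb R$, the parameter $\delta$ is induced from $\mathbb C^\times$, and the claim follows from
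$$\gamma_{\mathbb C}(s,z^{r}\bar z^{r'})=i^{r-r'}\,\Gamma_{\mathbb C}(1-s-r')/\Gamma_{\mathbb C}(s+r)\qquad(r-r'\in\mathbb Z),$$
written for the standard additive character.

Now let $\phi=\tau\oplus\phi_0\oplus\tau^\vee$, with $\phi_0$ tempered and orthogonal and the exponents of $\tau$ in $(0,\frac12]$. The order of the pole of $L(s,\delta\otimes\phi)$ at $\frac12$ is the multiplicity $c$ of $\delta\nu^{1/2}$ in $\tau$. Also $\varepsilon(\frac12,\delta\otimes(\tau\oplus\tau^\vee))=1$. Thus
$$\gamma(\tfrac12,\delta\otimes\phi)=(-1)^c\,\varepsilon(\tfrac12,\delta\otimes\phi_0).$$
If $\rho_0$ is the tempered part of $\rho$, hypotheses 2 and 3 therefore give
$$(-1)^n\varepsilon(\tfrac12,\delta\otimes\phi_{\rho_0})=(-1)^p\varepsilon(\tfrac12,\delta\otimes B).$$
Apply (2) to $(\pi,\sigma)$, and Lemma 6 to $(E,\rho)$. Both compute $\chi_\pi(\delta)$, and the discriminants agree. So the two root numbers are equal, and $n\equiv p\pmod2$. ∎

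## 4. Cusp forms that cannot exist

From now on $F$ is a number field and **condition (b) holds**. Each $L(s,\Pi_i\times\Sigma_j)$ is entire, so each is nonzero at $\frac12$. For $I\subset I_0$ and $J\subset J_0$, write $\Pi_I,\Sigma_J$ for the partial sums and $a_I,b_J$ for their degrees.

**Lemma 8.** *Let $\rho$ be a cuspidal representation of an even special orthogonal group $H$, with Arthur parameter $\Psi=\Pi_I[2]\boxplus\Sigma$ and $I\ne\emptyset$. Then every $\rho_v$ satisfies hypotheses 2 and 3 of Theorem 3, for $A=\Pi_{I,v}$ and $B=\Sigma_v$.*

*Proof.* We use test functions invariant under the full orthogonal group at each place. Take the $\Psi$-part of the stabilized discrete trace formula [A1, §3.3]:
$$I^H_{\mathrm{disc},\Psi}(f)=\sum_{H'}\iota(H,H')\,\widehat S^{H'}_{\mathrm{disc},\Psi}(f').$$
By (A), proper Levi subgroups contribute only parameters of the form $\Psi_1\boxplus\Psi_1^\vee\boxplus\Psi_-$ with $\Psi_1\neq0$. The summands of $\Psi$ are distinct and self-dual, so the left side is the trace on the $\Psi$-part of the discrete spectrum.

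By the stable multiplicity formula [A1, Theorem 4.1.2], the right side is a finite linear combination of products $\prod_vf'_v(\Psi'_v)$, where $\Psi'$ maps to $\Psi$. By linear independence of characters, $\rho_v$ occurs, up to outer conjugation, in one of the virtual characters $f_v\mapsto f'_v(\Psi'_v)$.

By [A1, (2.2.9) and (2.2.12)], $f'_v(\Psi'_v)$ is a linear combination of stable standard characters. Their parameters come from expanding the corresponding irreducible representations of general linear groups in standard modules. They therefore have the stated infinitesimal parameter, and exponents at most $\frac12$.

By the tempered character identities and parabolic descent, their transfers to $H(F_v)$ are combinations of standard modules with the same two properties. Both properties pass to irreducible constituents, by (A) and the Langlands classification. ∎

**Proposition 9.** *There is no $\rho$ as in Lemma 8 such that $n_\delta(\rho_v)\ge[\Pi_{I,v}:\delta]$ for all $v$ and $\delta$.*

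*Proof.* Suppose there is. Take $\tau=\Pi_i$ with $i\in I$, and let $M(s)$ be the global intertwining operator on $\tau\nu^s\rtimes\rho$. The datum is cuspidal and the parabolic is maximal, so $M(s)$ has at most a simple pole at $s=\frac12$ [MW1, IV.3.11].

For a large finite set $S$ of places, the Gindikin–Karpelevich formula expresses $M(s)$ as $\bigotimes_{v\in S}M_v(s)$ times
$$\frac{L^S(s-\frac12,\tau\times\Pi_I)}{L^S(s+\frac32,\tau\times\Pi_I)}\cdot\frac{L^S(s,\tau\times\Sigma)}{L^S(s+1,\tau\times\Sigma)}\cdot\frac{L^S(2s,\tau,\wedge^2)}{L^S(2s+1,\tau,\wedge^2)}.\tag{4}$$
Put $d_v=\sum_\delta[\tau_v:\delta][\Pi_{I,v}:\delta]$. This is the order of the pole of $L(s,\tau_v\times\Pi_{I,v})$ at $0$. The complete function $L(s,\tau\times\Pi_I)$ has a simple pole at $0$.

So at $s=\frac12$, the first quotient in (4) has pole order $1-\sum_{v\in S} d_v$, with zeros counted negatively. The second is finite and nonzero by (b). The third has a simple pole. Thus (4) has pole order $2-\sum_{v\in S}d_v$.

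It remains to show that $M_v(s)$ has a pole of order at least $d_v$. Let $A'\nu^{1/2}$ be the product of the Langlands factors of $\rho_v$ with exponent $\frac12$. Compose $M_v(s)$ with the surjection induced by the Langlands operator of $\rho_v$. This does not change the pole order.

By the product formula for intertwining operators, the composite is the operator
$$\tau_v\nu^s\times A'\nu^{1/2}\to A'\nu^{1/2}\times\tau_v\nu^s\tag{5}$$
followed by a second operator. All remaining exponents of $\rho_v$ are less than $\frac12$, by Lemma 8. So at $s=\frac12$ the second operator is the Langlands operator of a standard module, and is holomorphic and nonzero.

Near $\frac12$, the operator (5) is $L(s-\frac12,\tau_v\times A'^\vee)$ times a holomorphic invertible operator. Hence $M_v(s)$ has pole order
$$\sum_\delta[\tau_v:\delta]\,n_\delta(\rho_v)\ge d_v.$$
So $M(s)$ has at least a double pole, a contradiction. ∎

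## 5. Residual representations and their descents

### 5.1. The residues

Given $I,J$, list the $\Pi_i$ with $i\in I$, followed by the $\Sigma_j$ with $j\in J$, as $\tau_1,\dots,\tau_r$. Put $s_\alpha^0=1$ for the former and $s_\alpha^0=\frac12$ for the latter. Let $\mathrm{Eis}(f,\mathbf s)$ be the Eisenstein series induced from $\tau_1\nu^{s_1}\otimes\dots\otimes\tau_r\nu^{s_r}\otimes\pi$. Let $\mathcal E_{I,J}$ be the space of residues
$$\lim_{\mathbf s\to\mathbf s^0}\ \prod_\alpha(s_\alpha-s^0_\alpha)\,\mathrm{Eis}(f,\mathbf s).$$
Put $\ell_0=(a+b)/2$ and $\mathcal E=\mathcal E_{I_0,J_0}$.

**Lemma 10.** *(i) The limits exist, and $\mathcal E_{I,J}\cong\bigotimes_vJ(\Pi_{I,v}\nu,\Sigma_{J,v}\nu^{1/2};\pi_v)$.*

*(ii) A constant term of $\mathcal E_{I,J}$ along a maximal parabolic, restricted to the orthogonal factor of the Levi subgroup, lies in a sum of spaces $\mathcal E_{I',J'}$.*

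*(iii) The constant term of $\mathcal E$ along the parabolic with Levi subgroup $\mathrm{GL}_{a+b}\times\mathrm{SO}(V)$ has a nonzero Whittaker coefficient on $\mathrm{GL}_{a+b}$.*

*Proof.* The cuspidal constant terms are sums of terms $M(w,\mathbf s)f$, indexed by signed permutations $w$ of the blocks. Factor each operator into rank-one operators.

Those of general linear type have arguments $s_\alpha\pm s_\beta$ with $\alpha<\beta$. They are holomorphic at $\mathbf s^0$, because these arguments are nonnegative there and $\tau_\alpha\not\cong\tau_\beta$. The sign change of block $\alpha$ has at most a simple pole along $s_\alpha=s_\alpha^0$.

So the limits exist, and only those $w$ that change every sign survive. All cuspidal exponents of the residues are negative, so the residues are square-integrable [MW1, I.4.10–11].

Let $w_0$ give the Langlands operator of $\Pi_I\nu\times\Sigma_J\nu^{1/2}\rtimes\pi$. Its local components are holomorphic and nonzero at $\mathbf s^0$. The denominators of its unramified factor converge absolutely there. The numerators are
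$$L^S(s_\alpha,\tau_\alpha\times\Pi)\,L^S(2s_\alpha,\tau_\alpha,\mathrm{Sym}^2),\qquad L^S(s_\alpha+s_\beta,\tau_\alpha\times\tau_\beta),\qquad L^S(s_\alpha-s_\beta,\tau_\alpha\times\tau_\beta).$$
The last occurs only when $s_\alpha^0-s_\beta^0=\frac12$. By (b), the first has exactly a simple pole for each $\alpha$, and the others are finite and nonzero. Terms with different $w$ have different cuspidal data and cannot cancel.

Thus $\mathcal E_{I,J}$ is a nonzero semisimple quotient of the standard module. This proves (i).

The constant term along a maximal parabolic is a sum of Eisenstein series on its Levi subgroup, formed from $M(w,\mathbf s)f$ for minimal coset representatives $w$ [MW1, II.1.7]. The blocks remaining in the orthogonal factor keep their order and signs. The parameters in the general linear factor lie in the closed positive chamber, so that Eisenstein series is holomorphic. Taking residues proves (ii).

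In (iii), a single nonzero term survives. Its general linear part is the Eisenstein realization of $\Sigma\nu^{-1/2}\times\Pi\nu^{-1}$, which is irreducible. Its Whittaker coefficient is a product of nonzero local Jacquet functionals, divided by values $L^S(t,\tau_\alpha\times\tau_\beta)$ with $\alpha\ne\beta$ and $t\in\{1,\frac32\}$. These values are finite and nonzero. ∎

### 5.2. A nonzero Bessel coefficient

**Lemma 11.** *$\mathcal F_{\ell_0,e}\mathcal E\neq0$ for some $e$.*

*Proof.* Write $\ell=\ell_0$. Lemma 10(iii) gives a nonzero degenerate Whittaker coefficient whose nilpotent element has partition $[2\ell,2\ell,1^{a+1}]$. By [GGS, Theorem C], the Fourier coefficient attached to an $\mathfrak{sl}_2$-triple for this element is also nonzero.

This partition is not special. By [JLS, §11], a nonzero Fourier coefficient for a non-special partition implies one for its special expansion. Here the expansion is $[2\ell+1,2\ell-1,1^{a+1}]$.

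We pass from this coefficient to a Bessel coefficient by a standard root exchange. Choose bases $e_i$ ($|i|\le\ell$) and $e'_j$ ($|j|\le\ell-1$) of the two long Jordan blocks, of weights $2i$ and $2j$. Identify the orthogonal Lie algebra with $\wedge^2$. The coefficient is the integral over the subgroup of weights at least $2$. Its character is supported on the $e_{i+1}\wedge e_{-i}$ and the $e'_{j+1}\wedge e'_{-j}$.

For $k=0,\dots,\ell-2$ in turn, remove the root groups $e'_j\wedge e_{1-i}$ and insert the root groups $e_i\wedge e'_{-j}$, where $1\le i\le j\le\ell-1$ and $j-i=k$. At each step the two families are abelian and normalize the remaining group and its character. Their commutators lie in that group, and the resulting pairing has a triangular matrix with nonzero diagonal. So each exchange preserves nonvanishing [GRS, Lemma 7.1 and Corollary 7.1].

The final group contains $N_\ell$ for the flag $e_\ell,\dots,e_1$. After rescaling the basis, its character restricts to $\psi_\ell$ with $e=e_0$. ∎

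### 5.3. The unramified calculation

**Lemma 12.** *Suppose $\mathcal F_{\ell,e}\mathcal E_{I,J}\ne0$ with $\ell\ge\ell_0$, and let $\mathrm{SO}(W')$ be the group on which these coefficients live. Then $\ell=\ell_0$, $J=J_0$, and $W'$ is the sum of $W$ and $a_I$ hyperbolic planes. Any irreducible cuspidal representation pairing nontrivially with these coefficients has Arthur parameter $\Pi_I[2]\boxplus\Sigma$.*

*Proof.* Work at a finite place $v$ where all data are unramified. Let $D_\ell$ be the exact functor of $(N_\ell,\psi_\ell)$-coinvariants, for the given value of $(e,e)$. It is understood to be zero if no decomposition (1) exists.

We use the Leibniz rule of [GRS, Theorem 5.1]. The module $D_\ell(\tau\rtimes X)$ has a filtration by the modules
$$\tau^{(t)}\nu^{1/2}\rtimes D_{\ell-t}(X),\qquad t\le\ell,$$
up to outer conjugation, together with a term that vanishes if $\tau^{(t)}=0$ for all $t>\ell$. Here $\tau^{(t)}$ is the Bernstein–Zelevinsky derivative.

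Group the Satake characters of each of $\Pi_I$, $\Pi_{I_0\setminus I}$ and $\Sigma_J$ into inverse pairs. For $\Sigma_J$, a set $Q$ of at most two distinct characters of square one remains. Then $\mathcal E_{I,J,v}$ is a subquotient of $\tau\rtimes X$, defined as follows.

- The representation $\tau$ has one factor $\chi\circ\det_3$, $\chi$, or $\chi\circ\det_2$ for each pair of the three respective kinds.
- If $Q=\emptyset$, then $X$ is the trivial representation of $\mathrm{SO}_1$.
- Otherwise choose $\chi_1\in Q$, and let $X$ be $\chi_1$ composed with the spinor norm of split $\mathrm{SO}_3$. If $Q=\{\chi_1,\chi_2\}$, add the factor $\chi_2\nu^{1/2}$ to $\tau$.

So $\tau$ is induced from $h=a/2+\lfloor b_J/2\rfloor$ characters, and its highest derivative has order $h$. Also $D_t(X)=0$ for $t>0$. Nonvanishing forces $\ell\le h$. Hence $\ell=h=\ell_0$, $J=J_0$, and $\dim W'=2a_I+b$.

Only $\tau^{(h)}\nu^{1/2}\rtimes D_0(X)$ remains. Its general linear factors are $\chi\circ\det_2$ for the pairs in $\Pi_I$, and $\chi$ for the pairs in $\Sigma$.

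If $Q=\emptyset$, then $W'_v$ is split. Otherwise $|Q|=2$, since $b$ is even. In that case, if $W'_v$ were split, the remaining pair of Satake characters would be $\{\chi_1,\chi_1\}$. Interchanging $\chi_1$ and $\chi_2$ would give a different cuspidal support for the same nonzero module. So $W'_v$ is not split, and the remaining pair is $Q$.

In both cases the Satake parameter is that of $\Pi_I[2]\boxplus\Sigma$. In particular, $W'$ and $W$ have the same discriminant. Each differs from $V$ by a line in the Witt group, and the discriminant determines that line. So $W'$ and $W$ are Witt equivalent. ∎

### 5.4. Nonvanishing of the twisted descent

**Proposition 13.** *For some $e$, the space $\mathcal F_{\ell_0,e}\mathcal E_{\emptyset,J_0}$ pairs nontrivially with a cuspidal representation $\rho$ of $\mathrm{SO}(W)$ whose parameter is $\Sigma$.*

*Proof.* Among the nonzero spaces $\mathcal F_{\ell,e}\mathcal E_{I,J}$ with $\ell\ge\ell_0$, choose one with $\dim W'$ minimal. One exists by Lemma 11, and Lemma 12 describes it.

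We use the constant term formula [GRS, Theorems 7.2–7.3]. It expresses the constant term of $\mathcal F_{\ell,e}\varphi$, along the stabilizer of an isotropic $p$-space, through sums and integrals of translates of
$$\mathcal F_{\ell+i,e}(\varphi_{P_{p-i}}),\qquad0\le i\le p.$$
Here $\varphi_{P_j}$ is the constant term along the stabilizer of an isotropic $j$-space. These coefficients live on a space of dimension $\dim W'-2p$, so they vanish by Lemma 10(ii) and minimality.

Our coefficients are therefore cuspidal, and pair nontrivially with an irreducible cuspidal representation $\rho$. Its parameter is $\Pi_I[2]\boxplus\Sigma$, and
$$\mathcal B\big(J(\Pi_{I,v}\nu,\Sigma_v\nu^{1/2};\pi_v),\rho_v\big)\ne0\quad\text{for every }v.$$
If $I\neq\emptyset$, then Lemma 8 and Theorem 3 give $n_\delta(\rho_v)\ge[\Pi_{I,v}:\delta]$ for all $v$ and $\delta$. This contradicts Proposition 9. Hence $I=\emptyset$. ∎

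## 6. Proof of Theorem 1

We must prove (b)⇒(a). Take $\rho$ from Proposition 13 and put $\ell=\ell_0$.

### 6.1. The period of $\pi\otimes\rho$ is nonzero

For the Eisenstein series defining $\mathcal E_{\emptyset,J_0}$, the integral
$$\int_{[\mathrm{SO}(W)]}\mathcal F_{\ell,e}\mathrm{Eis}(f,\mathbf s)(h)\,\varphi_\rho(h)\,dh\tag{6}$$
is not identically zero, since it has a nonzero residue. It unfolds to the Bessel period of $\pi\otimes\rho$ [GPR; JZ, §4]. We recall the argument, to show that it covers noncuspidal $\Sigma$ and both relative sizes of $V$ and $W$.

Suppose that this period vanishes identically. In the range of absolute convergence, write the Eisenstein series as a sum over rational isotropic $b$-spaces $Z$. The term of $Z$ is invariant under the unipotent radical $N_Z$ of its stabilizer. As a function on $\mathrm{SO}(Z^\perp/Z)\cong\mathrm{SO}(V)$, it belongs to $\pi$.

Every $N_\ell(F)$-orbit contains a space $Z$ spanned by some $z_i$, some $z_i^*$, and an isotropic subspace $Z'\subset W\perp Fe$. The character $\psi_\ell$ is nontrivial on $N_\ell\cap N_Z$ in either of two situations: $z_i\in Z$ but $z_{i+1}\notin Z$, or $z_i\in Z^\perp$ but $z_{i+1}\notin Z^\perp$. Such orbits contribute zero.

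There remain the spaces $Z=\langle z_1^*,\dots,z_t^*\rangle\oplus Z'$, where $Z'\subset W$ unless $t=\ell$. There are three cases.

- If $Z'=0$, the unfolded integral has the Bessel period of $\pi\otimes\rho$ as an inner integral.
- If $0\ne Z'\subset W$, the unipotent radical of the stabilizer of $Z'$ in $\mathrm{SO}(W)$ lies in $N_Z$. The contribution vanishes because $\rho$ is cuspidal.
- If $Z'\not\subset W$, the stabilizer of $Z'$ in $\mathrm{SO}(W)$ is an extension of $P'\times\mathrm{SO}(V)$ by a unipotent group $N'\subset N_Z$. Here $P'$ is the mirabolic subgroup of $\mathrm{GL}(Z')$. Integrate $\varphi_\rho$ over $[N']$, and over $[\mathrm{SO}(V)]$ against a vector of $\pi$. The result is a cuspidal function on $[P']$ whose Whittaker coefficients are Bessel periods of $\pi\otimes\rho$. It vanishes by the Fourier expansion of Piatetski-Shapiro and Shalika.

So (6) vanishes identically, a contradiction.

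### 6.2. Identification of $\rho$

We now know that $\mathcal B(\pi_v,\rho_v)\ne0$ for every $v$. By (A) and (B), each $\rho_v$ is isomorphic to $\sigma_v$ or to its outer conjugate. Let $c\in\mathrm O(W)(F)$ have determinant $-1$.

Suppose $\sigma$ is isomorphic to neither $\rho$ nor $\rho^c$. Then some $\sigma_v$ is not invariant under outer conjugation, so $\sigma,\sigma^c,\rho,\rho^c$ are four distinct cuspidal representations. We have
$$L^2([\mathrm O(W)])=\mathrm{Ind}_{\mathrm O(W)(F)\,\mathrm{SO}(W)(\mathbb A)}^{\mathrm O(W)(\mathbb A)}L^2([\mathrm{SO}(W)]).$$
This space then contains the direct sum of the representations induced from $\sigma$ and from $\rho$ on $\mathrm{SO}(W)(\mathbb A)$. The two are isomorphic, since $\rho$ and $\sigma$ are conjugate under $\mathrm O(W)(\mathbb A)$. This contradicts multiplicity one in (A).

Thus $\sigma$ is isomorphic to $\rho$ or to $\rho^c$. By §6.1 and the remark on outer conjugation in §2, both have nonzero period with $\pi$. This proves Theorem 1. ∎
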